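\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\Cal}{\operatorname{Cal}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Only hyperbolic periodic orbits]{Area-preserving maps and Reeb flows\\ with only hyperbolic periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a $C^\infty$ area-preserving diffeomorphism of the 2-sphere whose periodic points are all hyperbolic, and a smooth star-shaped hypersurface in $\R^4$ whose closed characteristics are all hyperbolic. In particular, the periodic Floer homology of $S^2$ and the embedded contact homology of the tight $S^3$ can be computed with no elliptic orbits. The main tool is a smoothing theorem for infinitely renormalizable area-preserving maps.
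\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a closed oriented surface with an area form, and let $f$ be an area-preserving diffeomorphism of $F$. An orbit of period $q$ is \emph{hyperbolic} if the eigenvalues of $df^q$ along it lie off the unit circle. The chain complex of Hutchings's periodic Floer homology \cite{H1} singles out these orbits: a generator may repeat an elliptic orbit any number of times, but may use a hyperbolic orbit only once. Lee and Taubes \cite{LT} identified the homology of this complex with a Seiberg--Witten Floer cohomology. Their theorem is now the main source of periodic orbits for such maps \cite{CPZ,EH}, but it does not say which kinds of orbits must occur. This article shows that elliptic orbits need not occur at all, even on the sphere, and proves the same for Reeb flows on the tight 3-sphere. We begin with the background to the question; the theorems are in Section \ref{sec:thms}.

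\subsection{Elliptic orbits and Floer homology}

Suppose that $F=S^2$ and that all periodic orbits are non-degenerate. The Lefschetz formula, which is the Euler characteristic version of the computation of periodic Floer homology, reads
\begin{equation}\label{eq:zeta}
\prod_{\text{elliptic}}\frac1{1-t^{q}}\ \prod_{\text{pos.\ hyp.}}(1-t^{q})\ \prod_{\text{neg.\ hyp.}}(1+t^{q})=\frac1{(1-t)^2}.
\end{equation}
Here $q$ is the period, and a hyperbolic orbit is positive or negative according to the sign of its eigenvalues. The two elliptic fixed points of an irrational rotation account for the right side. Finitely many hyperbolic orbits cannot do so. Infinitely many could, since $(1-t)^{-1}=\prod_k(1+t^{2^k})$.

Whether such a conservative system must have a non-hyperbolic periodic orbit is an old question; see \cite{E,He,CO} for its versions for convex hypersurfaces, surface maps and geodesic flows. The known results point toward a positive answer. Newhouse \cite{N} proved that a $C^1$-generic area-preserving map is Anosov or has dense elliptic points. Contreras and Oliveira \cite{CO} found elliptic closed geodesics for a $C^2$-dense set of metrics on $S^2$. Non-hyperbolic closed characteristics exist on symmetric convex hypersurfaces \cite{DDE}, and this extends to symmetric dynamically convex contact forms \cite{AM}. For star-shaped hypersurfaces, Viterbo \cite{V} showed that if all closed characteristics are hyperbolic then there are infinitely many.

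The opposite extreme is understood. A non-degenerate Reeb flow in dimension three with only elliptic orbits has exactly two of them \cite{HT}. Recent work of Asaoka and Shibata \cite{AS} and of Shibata \cite{Sh} produces positive hyperbolic orbits, and \cite{H2} surveys three-dimensional Reeb dynamics.

On the side of examples, Katok's Bernoulli diffeomorphisms of $S^2$ \cite{K} have only finitely many non-hyperbolic periodic points. Without area preservation there are diffeomorphisms of $S^2$ with only saddles. They were constructed in class $C^1$ by Bowen and Franks \cite{BF}, in class $C^2$ by Franks and Young \cite{FY}, and in class $C^\infty$ by Gambaudo, van Strien and Tresser \cite{GST}. The last construction uses strong dissipation. To our knowledge, no smooth conservative example was known.

\subsection{The main theorems}\label{sec:thms}

\begin{thm}\label{thm:A}
The 2-sphere has a $C^\infty$ area-preserving diffeomorphism whose periodic points are all hyperbolic. So does every closed oriented surface.
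\end{thm}

\begin{thm}\label{thm:B}
The standard contact structure on $S^3$ has a $C^\infty$ contact form whose closed Reeb orbits are all hyperbolic. Equivalently, there is a smooth compact star-shaped hypersurface in $\R^4$ whose closed characteristics are all hyperbolic.
\end{thm}

A hyperbolic orbit and its iterates are non-degenerate, so the Floer complexes of these systems are defined.

\begin{cor}
The periodic Floer homology of $S^2$ in every degree, and the embedded contact homology of the tight $S^3$, are computed by complexes in which every generator is a finite set of distinct hyperbolic orbits.
\end{cor}

\noindent\textit{Remarks.} (1) The examples have saddle connections, and we do not claim that they survive perturbation. Whether Newhouse's dichotomy holds $C^\infty$-generically is not decided here. Theorem \ref{thm:A} shows that, on $S^2$, no such dichotomy holds for all non-degenerate maps.

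(2) We do not claim that the hypersurface in Theorem \ref{thm:B} is convex, or that its flow is a geodesic flow. Those two versions of the question are not settled here. Theorem \ref{thm:B} shows that a positive answer to the convex one cannot follow from the contact condition and the Floer homology alone.

\subsubsection*{Proving the theorems}
No Floer theory is used. Section \ref{sec:model} blows up the singular points of a pseudo-Anosov map of the sphere, as in Przytycki \cite{P} and Berger--Turaev \cite{BT}. The result is a map of a disc that permutes three holes and is hyperbolic outside them. Inserting a small copy of the map into one hole, and repeating forever as in \cite{BF,FY}, removes every non-hyperbolic periodic point. But the limit is not smooth. The main step, Theorem \ref{thm:smooth}, realizes the same return maps with a $C^\infty$ diffeomorphism. Its proof has three ingredients.

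\begin{itemize}
\item Up to an error $\varepsilon$, a map is a product of $\varepsilon^{-o(1)}$ commutators of shears (Section \ref{sec:words}). This is an analog of the Solovay--Kitaev theorem \cite{DN}. Approximation by products of shear-like maps goes back to Turaev \cite{T}.
\item A commutator of shears at a tiny scale $\rho$ is exactly a word of length $O(\log(1/\rho))$ in two fixed maps and in maps of size about $\rho^2$ (Section \ref{sec:stretch}). The use of conjugations and commutators here recalls the distortion arguments of \cite{CF,Av}.
\item The factors of a word can be applied one at a time along a long cycle of discs (Section \ref{sec:smooth}). Each scale then produces the two fixed maps that the next scale needs. The hierarchy resembles that of self-simulating tilings \cite{DRS}.
\end{itemize}
Section \ref{sec:reeb} deduces Theorem \ref{thm:B}.

\subsection{Notation and conventions}

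All maps are $C^\infty$ unless we say otherwise. Products are compositions, with the rightmost factor acting first, and $[a,b]=aba^{-1}b^{-1}$. If the area form is $dx\wedge dy$, then $X_H=(-\partial_yH,\partial_xH)$ and $\{G,H\}=G_xH_y-G_yH_x$.

The closed unit disc is $D$, and $\G$ is the group of area-preserving diffeomorphisms of $\R^2$ with compact support in the interior of $D$. We use the following standard facts \cite{MS,Sm}. Every $h\in\G$ is the time-one map of a Hamiltonian $H_t$ with compact support in the interior of $D$. The Calabi invariant $\Cal(h)=\int_0^1\!\int H_t\,dx\,dy\,dt$ is a homomorphism. It extends to all compactly supported area-preserving maps of $\R^2$, and it is Lipschitz in the $C^1$ norm near the identity of $\G$.

Write $\|h\|_r$ for the $C^r$ norm of $h-\id$. If $B$ is the disc with center $c$ and radius $s\le1$, the \emph{copy} of $h$ in $B$ is $h^B(z)=c+s\,h((z-c)/s)$. For $r\geq1$,
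\begin{equation}\label{eq:copy}
\|h^B\|_r\le s^{1-r}\|h\|_r,\qquad \Cal(h^B)=s^4\Cal(h).
\end{equation}
The letter $C$ denotes constants that may change from line to line. Throughout,
\[
\sigma=10^{-3},\qquad a=\log\tfrac{3+\sqrt5}2,\qquad \kappa=6a.
\]

\section{The self-similar model}\label{sec:model}

This section constructs the model map, states the smoothing theorem, and deduces Theorem \ref{thm:A} from it.

\subsection{Collars}

Give $\R\times\R/\Z$ the area form $dJ\wedge d\varphi$. For a function $u$ on $\R/\Z$, let $E_u$ be the time-one map of the Hamiltonian $Ju(\varphi)$. Its flow is
\[
\dot\varphi=u(\varphi),\qquad \dot J=-Ju'(\varphi).
\]
Suppose that $u$ has zeros and that they are simple. Then the periodic points of $E_u$ on $\{J=0\}$ are these zeros, and they are hyperbolic. The flow commutes with multiplication of $J$ by any nonzero constant. If $u$ is odd, it also commutes with $(J,\varphi)\mapsto(-J,-\varphi)$. Set
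\[
u_n(\varphi)=\frac{\kappa}{2\pi n}\sin(2\pi n\varphi).
\]

An area-preserving map of a compact surface has \emph{type $u$} along a boundary circle if it equals $E_u$ in some collar coordinates $(J,\varphi)$, with $J\geq0$ and area form $dJ\wedge d\varphi$. This is unaffected by rescaling the area form. Two maps of type $u_n$ glue to a smooth area-preserving map under $(J,\varphi)\sim(-J,-\varphi)$.

We also use Moser's theorem in the following form. Between two diffeomorphic compact connected oriented surfaces of equal area there is an area-preserving diffeomorphism that matches given collar coordinates near the boundary.

\subsection{Blowing up cone points}

Let $P=T^2/\pm1$, and let $A$ be the map of $P$ induced by $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. The flat sphere $P$ has four cone points of angle $\pi$. The map $A$ fixes one of them and permutes the other three cyclically. There are local Euclidean coordinates $(x,y)$, defined up to sign and translation, in which $dA=\pm\operatorname{diag}(e^{-a},e^a)$.

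Let $\Sigma\to P$ be a finite cover branched only over the cone points, and let $\tilde A$ be a lift of $A^p$ with $p\geq1$. At a point of $\Sigma$ with total angle $n\pi$, take polar coordinates $(\varrho,\vartheta)$ and put
\[
J=\tfrac12 n\pi\varrho^2,\qquad\varphi=\vartheta/(n\pi).
\]
The area form is $dJ\wedge d\varphi$, and $Ju_n(\varphi)=3a\,xy$. To \emph{blow up} the point is to replace it by the circle $\{J=0\}$. Call a fixed point of $\tilde A$ \emph{unrotated} if $\tilde A$ is the time-one map of $pa\,xy$ near it. A fixed point of angle $\pi$ is unrotated, and any fixed point is unrotated for some power of $\tilde A$.

\begin{lemma}\label{lem:germ}
There is a constant $\eta>0$ with the following property. Take finitely many unrotated fixed points of $\tilde A$. At each one, of angle $n\pi$ say, choose $u$ so that the function $s\mapsto2\pi n\,u(s/2\pi n)$ is within $\eta$ of $\kappa\sin s$ in the $C^2$ norm. Then $\tilde A$ can be changed near these points to an area-preserving homeomorphism that equals $E_u$ near each of them. Away from these points and the cone points, the new map is smooth and its periodic points are hyperbolic.
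\end{lemma}

\begin{proof}
Near one of the points write $Ju(\varphi)=3a\,xy+E$. The function $E$ is homogeneous of degree two in $\varrho$, and its Hessian has norm at most $C\eta$. Put
\[
H=k(\varrho)\,xy+\chi(\varrho/\varrho_1)E .
\]
Here $\chi$ is a fixed cutoff that equals $1$ near $0$, and $\varrho_1$ is small. The function $k$ is monotone, equals $3a$ near $0$, equals $pa$ outside a small neighborhood of the point, and satisfies $|\varrho k'|+|\varrho^2k''|\le\eta$. This is arranged by letting $k$ vary slowly in $\log\varrho$.

Near the point, replace $\tilde A$ by the time-one map of $H$. The two agree wherever the trajectory misses the region where $H\ne pa\,xy$. The Hessian of $H$ is within $C\eta$ of $k$ times that of $xy$, and $k\geq a$. Hence the quadratic form $Q=dy^2-dx^2$ satisfies
\[
\tfrac{d}{dt}Q(\xi)\geq(2a-C\eta)|\xi|^2
\]
along the linearized flow. For small $\eta$, the new map therefore strictly increases $Q$ on every nonzero tangent vector. So does the linearized return map of any periodic orbit. It then has no eigenvalue of modulus one, because the Hermitian extension of $Q$ would be preserved on an eigenvector.
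\end{proof}

\subsection{Seeds and the smoothing theorem}

Let $D_0,D_1,D_2\subset D$ be the closed discs of radius $\sigma$ centered at $(0,0)$, $(\frac12,0)$ and $(-\frac12,0)$. Their interiors are the \emph{holes}.

\begin{defn}
A \emph{seed} is a pair $(\Lambda,M)$ of area-preserving diffeomorphisms of $D$ such that:
\begin{itemize}
\item The map $g=\Lambda^{-1}M$ belongs to $\G$, and $\Cal(g)=0$.
\item $M$ sends $D_1$ to $D_2$ and $D_2$ to $D_0$ by translations. On $D_0$ it is $\Lambda^{D_0}$ followed by the translation to $D_1$.
\end{itemize}
\end{defn}

\begin{lemma}\label{lem:seed}
There is a seed such that $\Lambda$ has type $u_1$ along $\partial D$ and every periodic point of $M$ outside the holes is hyperbolic.
\end{lemma}

\begin{thm}\label{thm:smooth}
For every seed $(\Lambda,M)$ there is a $C^\infty$ area-preserving diffeomorphism $f$ of $D$, equal to $\Lambda$ near $\partial D$, with the following property. The linearized return map of each periodic orbit of $f$ is conjugate to that of a periodic orbit of $M$ lying outside the holes.
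\end{thm}

The proof of Theorem \ref{thm:smooth} occupies Sections \ref{sec:words}--\ref{sec:smooth}. The lemma and the theorem together give:

\begin{cor}\label{cor:disc}
There is a smooth area-preserving map of $D$, of type $u_1$ along $\partial D$, whose periodic points are all hyperbolic.
\end{cor}

\begin{proof}[Proof of Lemma \ref{lem:seed}]
Apply Lemma \ref{lem:germ} to $A$ at its fixed cone point, with $u=u_1$, and blow up that point. Label the other cone points so that $A$ sends $p_0\mapsto p_1\mapsto p_2\mapsto p_0$. Take the coordinates $(J,\varphi)$ at $p_1$, push them forward by $A$ to $p_2$ and then to $p_0$, and blow up the three points in these coordinates. The steps $p_1\mapsto p_2$ and $p_2\mapsto p_0$ are then the identity in collar coordinates. The step $p_0\mapsto p_1$ is the time-one map of $3a\,xy$, which is $E_{u_1}$. We obtain a smooth map of a four-holed sphere with only hyperbolic periodic points.

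Rescale the area and use Moser's theorem to identify this surface with the complement of the holes in $D$. Do so with collar coordinates
\[
\big(\pi(1-|z|^2),\,-\tfrac1{2\pi}\arg z\big)\quad\text{and}\quad\big(\pi(|z-c_k|^2-\sigma^2),\,\tfrac1{2\pi}\arg(z-c_k)\big)
\]
along $\partial D$ and $\partial D_k$ respectively, where $c_k$ is the center of $D_k$. Let $\Lambda$ be the time-one map of a Hamiltonian on $D$ that equals $Ju_1$ near $\partial D$. Define $M$ on the holes as the definition of a seed requires. Since $u_1$ is odd, $M$ is smooth, and $g=\Lambda^{-1}M\in\G$.

Finally, replace $(\Lambda,M)$ by $(\Lambda h,Mh^{D_0})$ with $h\in\G$. This leaves $M$ unchanged outside the holes and changes $\Cal(g)$ by $(\sigma^4-1)\Cal(h)$. A suitable $h$ makes $\Cal(g)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For the sphere, glue two copies of the map in Corollary \ref{cor:disc}. For other surfaces, note that $A^3$ fixes all four cone points of $P$. Blowing them up gives a map of a four-holed sphere, of type $u_1$ along each boundary circle, with only hyperbolic periodic points. Every closed oriented surface can be assembled from four-holed spheres and discs. Moser's theorem then adjusts the area form.
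\end{proof}

\section{Words in commutators of shears}\label{sec:words}

\subsection{Letters}

A \emph{profile} is a smooth function $v\colon\R\to[-1,1]$ with compact support in $(-1,1)$ and integral zero. It defines the shears
\[
S_v(x,y)=(x,\,y+v(x)),\qquad T_v(x,y)=(x-v(y),\,y).
\]
If $V$ is the compactly supported primitive of $v$, these are the time-one maps of $V(x)$ and $V(y)$. A quarter turn conjugates $S_v$ to $T_v$.

\begin{defn}
A \emph{letter} is an element $c\in\G$ together with a presentation in one of the forms
\[
[S,T],\qquad [T',[S',[S,T]]],\qquad [S',[T',[S,T]]],
\]
where $S,S'$ are shears of the first kind and $T,T'$ of the second. Write $|c|_r$ for the largest $C^r$ norm of its profiles.
\end{defn}

Thus a letter is a product of at most $22$ shears. It depends on them only locally:

\begin{lemma}\label{lem:local}
In the presentation of a letter, replace each shear by a bijection of $\R^2$ that agrees with it on $[-10,10]^2$. Suppose that no point outside $[-1,1]^2$ is moved by the replacements of both $S$ and $T$. Then the value of the expression does not change.
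\end{lemma}

\begin{proof}
Let $\alpha,\beta$ be bijections, and let $I$ be the set of points moved by both. Then
\begin{equation}\label{eq:supp}
[\alpha,\beta]\ \text{fixes every point } z \text{ outside } I\cup\alpha(I)\cup\beta(I).
\end{equation}
Indeed, if $\beta$ moves $z$, then $\alpha$ fixes both $z$ and $\beta^{-1}z$. If $\beta$ fixes $z$, then it fixes $\alpha^{-1}z$ as well.

So the innermost commutator is supported in $[-2,2]^2$, both before and after the replacement. On that square it is computed inside $[-6,6]^2$, so it is unchanged. A conjugate $\alpha c\alpha^{-1}$ depends only on the restriction of $\alpha$ to the support of $c$. Each further commutator enlarges the support by at most $1$, so these are unchanged too.
\end{proof}

The lemma allows us to cut off the Hamiltonians of the shears far away. Hence every letter has Calabi invariant zero. The same argument gives the following.

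\begin{lemma}\label{lem:parallel}
Let $c$ be a letter. Take discs $B\subset D$ of a common radius $s$, with centers on the $x$-axis at mutual distance at least $100s$. Then $\bar c=\prod_Bc^B$ is a letter, and $|\bar c|_r\le s^{-r}|c|_r$.
\end{lemma}

\begin{proof}
Let $x_B$ be the center of $B$. Replace each profile $v$ of a shear of the first kind by $\sum_Bs\,v((x-x_B)/s)$, and each profile of the second kind by $s\,v(y/s)$. By \eqref{eq:supp}, the resulting expression is supported within distance $10s$ of the centers. Near $x_B$ it is the expression for $c^B$.
\end{proof}

\subsection{Short words}

\begin{prop}\label{prop:SK}
Let $g\in\G$ with $\Cal(g)=0$, and fix $r\geq1$. For every $\varepsilon>0$ there is a factorization
\[
g=c_1\cdots c_\ell\,q,
\]
where the $c_i$ are letters with $|c_i|_r\le1$, and $q\in\G$ satisfies $\|q\|_r\le\varepsilon$. It can be chosen so that $\log(\ell+1)=o(\log(1/\varepsilon))$ as $\varepsilon\to0$.
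\end{prop}

\begin{proof}
Let $n$ be a large integer. In this proof $O(\delta)$ denotes a quantity whose $C^s$ norm is at most $C_s\delta$ for every $s$, once $n$ is large. The constants do not depend on $n$ or on other indices. Steps 1--3 prove the following claim.

\smallskip
$(*)$ \emph{Fix $t\geq1$ and a closed disc $K$ in the interior of $D$, and put $\delta=n^{-t}$. Let $\phi\in\G$ be supported in $K$, with $\Cal(\phi)=0$ and $\phi=\id+O(\delta)$. Then there is a product $w$ of at most $Cn^{1/2}$ letters, with profiles $O(\delta^{1/4})$, such that $w^{-1}\phi=\id+O(\delta^{5/4})$. The letters are supported in a disc in the interior of $D$ that depends only on $K$.}

\subsubsection*{Step 1: Linearization}
A generating function for $\phi$ gives $G=O(\delta)$, supported in $K$, with $\phi=\id+X_G+O(\delta^2)$. The time-one map of $G$ is then within $O(\delta^2)$ of $\phi$, so $\int G=O(\delta^2)$. After subtracting a multiple of a fixed bump function we may assume $\int G=0$.

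Cover $K$ by finitely many open squares, each meeting $K$ and with closure in the interior of $D$. Use a partition of unity, and transfer integrals through the overlaps. This writes $G$ as a sum of functions that are $O(\delta)$, have integral zero, and are supported in fixed compact subsets of the squares.

\subsubsection*{Step 2: Expansion in Poisson brackets}
Consider one summand, in the square $I\times\tilde I$. Expand it in a Fourier series and multiply by a product cutoff. This gives
\[
\sum_k\gamma_k\,a_k(x)b_k(y).
\]
The index $k$ runs over frequencies and the choices of sine or cosine. The functions $a_k,b_k$ are supported in fixed intervals $I'\Subset I$ and $\tilde I'\Subset\tilde I$. Each of their $C^s$ norms grows polynomially in $|k|$, while $|\gamma_k|\le C_p\delta(1+|k|)^{-p}$ for every $p$.

Fix $W\in C_c^\infty(I')$ and $\tilde W\in C_c^\infty(\tilde I')$ with $\int(W'')^2=\int(\tilde W'')^2=1$. Write
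\[
a_k=V_k'+\alpha_k(W'')^2,\qquad b_k=U_k'+\beta_k(\tilde W'')^2,
\]
with $V_k$ and $U_k$ supported in $I'$ and $\tilde I'$. The terms in $(W'')^2(\tilde W'')^2$ cancel, because $\sum\gamma_k\alpha_k\beta_k$ is the integral of the summand.

The other terms are brackets of functions of one variable. First, $V_k'(x)U_k'(y)=\{V_k,U_k\}$. Next, fix $Z\in C_c^\infty(I)$ with $Z'=1$ on $I'$. Fix also $\chi_1\in C_c^\infty(I)$ with integral $1$ and with support disjoint from that of $Z$. Define $Z_k\in C_c^\infty(I)$ by $Z_k'=V_k-(\int V_k)\chi_1$. Then $Z_k'Z'=V_k$, and
\[
\big\{\tilde W'(y),\{Z_k(x),\{Z(x),\tilde W(y)\}\}\big\}=-V_k'(x)\,\tilde W''(y)^2 .
\]
The term $W''(x)^2U_k'(y)$ is treated in the same way with the variables exchanged.

Thus $G$ is a sum of terms $\gamma\mathcal B$. Each $\mathcal B$ is a bracket of $d=2$ or $d=4$ functions of one variable, in one of the three patterns allowed for a letter. The norms of these functions grow polynomially in $|k|$, and the coefficients $\gamma$ obey the same bounds as the $\gamma_k$.

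\subsubsection*{Step 3: From brackets to letters}
For a term $\gamma\mathcal B$, take the time-$\tau$ maps of its $d$ functions, with $\tau=|\gamma|^{1/d}$, and form their iterated commutator. Change the sign of one function if necessary. Taylor's formula shows that the commutator is
\[
\id+\gamma X_{\mathcal B}+(\text{error}),
\]
where each $C^s$ norm of the error is at most $|\gamma|^{1+1/d}$ times a polynomial in $|k|$. Since the coefficients decay rapidly, the profiles are $O(\delta^{1/4})$, and the norms of the errors sum to $O(\delta^{5/4})$. By \eqref{eq:supp}, the commutator is supported within $O(\delta^{1/4})$ of $I\times\tilde I$. So it is a letter.

Let $w$ be the product of the letters with $|k|\le n^{1/4}$, taken over all the squares. There are at most $Cn^{1/2}$ of them. The omitted terms sum to $O(n^{-p})$ for every $p$. In each $C^s$, the distances of the letters from the identity sum to at most $C_s\delta$. Hence composing them adds their displacements up to $O(\delta^2)$. This gives $w=\id+X_G+O(\delta^{5/4})$, and $(*)$ follows.

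\subsubsection*{Step 4: Iteration}
Join the identity to $g$ by a smooth path in $\G$. Composing with the flow of a bump function, we may assume that $\Cal$ vanishes along the path. Subdivide it to write $g=\phi_n\cdots\phi_1$, with $\Cal(\phi_i)=0$ and $\phi_i=\id+O(1/n)$.

Letters have Calabi invariant zero, so $(*)$ applies again to $w^{-1}\phi$. Apply it $m$ times to each $\phi_i$, with $m$ fixed. Then $\phi_i=w_iq_i$, where $w_i=\id+O(1/n)$ is a product of at most $C_mn^{1/2}$ letters, and $q_i=\id+O(n^{-t})$ with $t=(5/4)^m$.

The partial products $w_i\cdots w_1$ and their inverses are bounded in every $C^s$. Moving the $q_i$ to the right therefore gives $g=w_n\cdots w_1q$ with $q=\id+O(n^{1-t})$. This uses at most $C_mn^{3/2}$ letters, and their profiles have $C^r$ norm at most $1$ for large $n$. Since $t$ can be made arbitrarily large, the proposition follows.
\end{proof}

\section{Letters at small scales}\label{sec:stretch}

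The copy of a letter in the disc $\rho D$ has $C^r$ norm of order $\rho^{1-r}$. The next proposition writes it as a short word whose factors are either fixed or very close to the identity.

\begin{prop}\label{prop:stretch}
There are $\Psi_1,\Psi_2\in\G$ with Calabi invariant zero, and constants $\rho_0>0$ and $C_r$, for which the following holds. For each $\rho\in(0,\rho_0]$ there is a positive integer $L=L(\rho)\le\log(1/\rho)$ such that every letter $c$ satisfies
\begin{equation}\label{eq:run}
c^{\rho D}=\prod_{l=1}^{22}\big(\Psi_1^{-L}K_l\Psi_1^{L}\big)\big(\Psi_2^{-L}K'_l\Psi_2^{L}\big)
\end{equation}
for some $K_l,K_l'\in\G$. Moreover, for each $r\geq1$,
\begin{equation}\label{eq:kick}
\|K_l\|_r,\ \|K_l'\|_r\le C_r\,\rho^2\big(\log(1/\rho)\big)^{2r+2}|c|_r
\end{equation}
whenever the right side is at most $1$.
\end{prop}

\begin{proof}
The proof has three parts.

\subsubsection*{Part 1: The maps $\Psi_1$ and $\Psi_2$}
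Choose a smooth odd function $\zeta$, supported in $[-\frac12,\frac12]$, with $\zeta(y)=y$ on $[-\frac14,\frac14]$ and $\zeta\geq0$ on $[0,\infty)$. Let $\Psi_1$ be the time-one map of $-\zeta(x)\zeta(y)$. Let $\Psi_2$ be its conjugate by the quarter turn that carries $S_v$ to $T_v$. Both have Calabi invariant zero. Where $|x|\le\frac14$, the flow of $\Psi_1$ is
\[
\dot x=x\zeta'(y),\qquad\dot y=-\zeta(y).
\]
It is linear on the square $Q=[-\frac14,\frac14]^2$.

Let $L$ be the largest integer for which $b=\rho e^L$ is at most $(\log(1/\rho))^{-2}$. Put $R=[-b,b]\times[-3b,3b]$. We claim that, for small $\rho$,
\begin{equation}\label{eq:corridor}
\Psi_1^{-L}(R)\subset\{|x|\le\tfrac18\},\qquad \Psi_1^{-L}(R)\cap\{|y|\le\tfrac14\}\subset\{|x|\le\rho\}.
\end{equation}

Follow a point of $R$ backward for time at most $L$. As long as $|x|\le\frac14$, the quantity $|y|$ does not decrease and $x\zeta(y)$ is constant. While $|y|\le\frac14$, the coordinate $x$ contracts at rate $1$.

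Suppose that $|y|$ reaches $\frac14$. A smooth non-negative function with compact support has derivative bounded by a constant times its square root. So $|\zeta'|\le C|\zeta|^{1/2}$ for $|y|\geq\frac14$. Hence $|\zeta(y)|^{-1/2}$ grows at a bounded rate along the backward trajectory, and
\[
|x|\le\frac{3b^2}{|\zeta(y)|}\le Cb^2L^2\le C\big(\log(1/\rho)\big)^{-2}.
\]
This is less than $\frac18$ for small $\rho$, which proves the first inclusion. If $|y|\le\frac14$ at the end, then the whole trajectory stayed in $Q$, and $|x|\le be^{-L}=\rho$. This proves the second.

\subsubsection*{Part 2: One shear}
Let $v=V'$ be a profile. Fix a cutoff $\chi$ that equals $1$ on $[-2,2]$ and is supported in $[-3,3]$. Let $K_v$ be the time-one map of
\[
\rho^2\,V(x/b)\,\chi(y/b).
\]
It is supported in $R$, and $K_{-v}=K_v^{-1}$. Its vector field has $C^r$ norm at most $C_r\rho^2b^{-r-1}\|v\|_{C^r}$. Since $b\geq e^{-1}(\log(1/\rho))^{-2}$, the map $K_v$ obeys \eqref{eq:kick}. Where $|y|\le b$,
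\[
K_v(x,y)=\big(x,\ y+\rho^2b^{-1}v(x/b)\big).
\]

Put $\tilde S_v=\Psi_1^{-L}K_v\Psi_1^L$. For small $\rho$, the map $\Psi_1^L$ equals $\operatorname{diag}(e^L,e^{-L})$ on $[-11\rho,11\rho]^2$. Hence on $[-10\rho,10\rho]^2$,
\[
\tilde S_v(x,y)=\big(x,\ y+\rho\,v(x/\rho)\big),
\]
which is $S_v$ rescaled by $\rho$. Define $\tilde T_v$ by conjugating with the quarter turn.

\subsubsection*{Part 3: The letter}
The map $\tilde S_v$ moves only points of $\Psi_1^{-L}(R)$. By \eqref{eq:corridor} and its rotated version, a point moved by both $\tilde S_v$ and $\tilde T_{v'}$ lies in $[-\rho,\rho]^2$. Lemma \ref{lem:local}, rescaled by $\rho$, now shows that $c^{\rho D}$ is obtained from the presentation of $c$ by replacing each $S_v$ by $\tilde S_v$ and each $T_v$ by $\tilde T_v$. This is a word of at most $22$ factors. Inserting factors with $K=\id$ puts it in the form \eqref{eq:run}.
\end{proof}

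\section{Proof of the smoothing theorem}\label{sec:smooth}

Fix a seed $(\Lambda,M)$ and put $g=\Lambda^{-1}M$.

\subsection{Finitely many insertions}

The \emph{level $j$ discs} are defined inductively. The only level $0$ disc is $D$. The level $j+1$ discs are the copies of $D_0,D_1,D_2$ in the level $j$ discs. So there are $3^j$ level $j$ discs, of radius $\sigma^j$. Their centers lie on the $x$-axis, at mutual distance at least $100\sigma^j$. Call $\sigma^jD$ the \emph{central} one. Define
\[
F_j=\Lambda\,g\,g^{\sigma D}\cdots g^{\sigma^{j-1}D}.
\]

\begin{lemma}\label{lem:Fj}
The map $F_j$ permutes the level $j$ discs cyclically. It is a translation on each non-central one. On the central one it is $\Lambda^{\sigma^jD}$ followed by a translation.

Each periodic orbit of $F_j$ that avoids the open level $j$ discs has linearized return map conjugate to that of a periodic orbit of $M$ outside the holes.
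\end{lemma}

\begin{proof}
The first statement holds for $F_1=M$. The map $F_{j+1}=F_j\,g^{\sigma^jD}$ differs from $F_j$ only on $\sigma^jD$, where it is $M^{\sigma^jD}$ followed by a translation. This gives the induction step. It also shows that the first return map of $F_{j+1}$ to $\sigma^jD$ is the copy of $M$.

Given an orbit as in the second statement, let $i<j$ be least such that the orbit avoids the open level $i+1$ discs. Then $F_j=F_{i+1}$ near the orbit. The orbit passes through $\sigma^iD$, where it is a copy of an orbit of $M$ outside the holes.
\end{proof}

Let $1\le e\le j$. List the level $e$ discs as $B_1,\dots,B_{3^e}$, in the order in which $F_e$ visits them, ending with the central one. Let $B_k^\circ$ be the level $j$ disc concentric with $B_k$. For $k<3^e$, the map $F_j$ equals $F_e$ on $B_k$, so it translates $B_k^\circ$ to $B_{k+1}^\circ$. Lemma \ref{lem:Fj} then gives the following.

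\begin{lemma}\label{lem:spread}
Let $h_1,\dots,h_m\in\G$ with $m\le3^e$. Then
\[
F_j\prod_{k=1}^m h_k^{B_k^\circ}
\]
permutes the level $j$ discs cyclically. Its first return map to $B_1^\circ$ is the copy of $\Lambda\,h_m\cdots h_1$.
\end{lemma}

\subsection{The choice of scales}

Let $\ell(r,\varepsilon)$ be the least number such that each of the five maps $g,\Psi_1^{\pm1},\Psi_2^{\pm1}$ has a factorization as in Proposition \ref{prop:SK} with at most that many letters. For each integer $k\geq2$ choose $T_k$ so that
\[
\log\big(\ell(k,\sigma^{kA})+1\big)\le A/k^3\qquad\text{for all }A\geq T_k .
\]
Start with $k_0=2$ and a positive integer $A_0\geq T_2$. Set $A_{n+1}=k_nA_n$. Set $k_{n+1}=k_n+1$ if $A_{n+1}\geq T_{k_n+1}$, and $k_{n+1}=k_n$ otherwise. Then
\[
A_n\geq T_{k_n},\qquad A_n\geq2^n,\qquad k_n\le n+2,\qquad k_n\to\infty.
\]
Define
\[
\Delta_n=A_{n+1}-A_n,\quad\varepsilon_n=\sigma^{k_nA_{n+1}},\quad\ell_n=\ell(k_n,\varepsilon_n),\quad m_n=1000A_{n+2}^2(\ell_n+1).
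\]
Let $e_n$ be the least integer with $3^{e_n}\geq m_{n+1}$. We have
\[
\log(\ell_{n+1}+1)\le A_{n+2}/k_{n+1}^3\le A_n/k_{n+1},\qquad\log A_{n+3}=o(A_n).
\]
Therefore
\begin{equation}\label{eq:scales}
e_n=o(A_n),\qquad A_n=o(A_{n+1}),\qquad\log A_{n+2}=o(A_{n+1}).
\end{equation}
Fix $n_0$ so that $e_n\le\Delta_n/2$ and $\sigma^{\Delta_n/2}\le\rho_0$ for all $n\geq n_0$.

For $n\geq n_0$, write $B_{n,k}$ and $B_{n,k}^\circ$ for the discs of Lemma \ref{lem:spread} with $e=e_n$ and $j=\Delta_n$. For $h\in\G$, let $h^{[n]}$ be the product of the copies of $h$ in all the discs $B_{n,k}$.

\subsection{The construction}

We construct one word for each $n\geq n_0$. Part 1 specifies the word except for some of its entries, and Parts 2--4 supply these.

\subsubsection*{Part 1: The $n$th word}
For $0\le i<\Delta_{n+1}$ put $\rho_{n,i}=\sigma^{\Delta_n-e_n+i}$. Then $\rho_{n,i}\le\rho_0$ and $\log(1/\rho_{n,i})\le7A_{n+2}$. With $L=L(\rho_{n,i})$, consider the expression
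\[
W_{n,i}=\prod_{l=1}^{22}\Big((\Psi_1^{[n]})^{-L}\,K_{n,i,l}\,(\Psi_1^{[n]})^{L}\Big)\Big((\Psi_2^{[n]})^{-L}\,K'_{n,i,l}\,(\Psi_2^{[n]})^{L}\Big).
\]
The maps $K_{n,i,l}$ and $K'_{n,i,l}$, which we call \emph{kicks}, are not yet specified. Now form
\begin{equation}\label{eq:word}
g\,g^{\sigma D}\cdots g^{\sigma^{\Delta_n-1}D}\ \cdot\ W_{n,0}\cdots W_{n,\Delta_{n+1}-1}\ \cdot\ Y_n ,
\end{equation}
where $Y_n$ is also not yet specified.

Fix factorizations $c_1\cdots c_\ell\,q$ of $g,\Psi_1^{\pm1},\Psi_2^{\pm1}$ with $\ell\le\ell_n$, $|c_j|_{k_n}\le1$ and $\|q\|_{k_n}\le\varepsilon_n$. Substitute them for every occurrence of these maps in \eqref{eq:word}. The result is the \emph{$n$th word}
\[
h_{n,m}\cdots h_{n,2}\,h_{n,1},\qquad h_{n,1}=Y_n .
\]
There are at most $616A_{n+2}^2$ occurrences of the maps $(\Psi_1^{[n]})^{\pm1}$ and $(\Psi_2^{[n]})^{\pm1}$, so $m\le m_n$. The entries other than $Y_n$ are of three kinds.

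\begin{itemize}
\item \emph{Large entries.} These have the form $c^{\sigma^iD}$, where $0\le i<\Delta_n$ and $c$ is a letter. We call $i$ the \emph{depth} of the entry. An entry $c_j^{[n]}$ is of this kind, with depth $0$, by Lemma \ref{lem:parallel}. In all cases
\begin{equation}\label{eq:large}
|c|_r\le\sigma^{-re_n}\qquad\text{for }r\le k_n .
\end{equation}
\item \emph{Corrections.} These are the entries $q^{\sigma^iD}$ and $q^{[n]}$.
\item \emph{Kicks.}
\end{itemize}
The large entries, the corrections, and the positions of all entries are now fixed for every $n$.

\subsubsection*{Part 2: The kicks}
The $(n+1)$st word has at most $3^{e_n}$ entries. Suppose that $h_{n+1,k}=c^{\sigma^iD}$ is a large entry of depth $i$. Its copy in $B_{n,k}^\circ$ is the copy in $B_{n,k}$ of $c^{\rho_{n,i}D}$. Apply Proposition \ref{prop:stretch} to $c$ with $\rho=\rho_{n,i}$. On $B_{n,k}$, define $K_{n,i,l}$ and $K'_{n,i,l}$ to be the copies of the resulting maps $K_l$ and $K'_l$. Do this for every large entry of depth $i$, and let these kicks be the identity elsewhere.

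All factors of $W_{n,i}$ are supported in the discs $B_{n,k}$. On a disc where its kicks are trivial, $W_{n,i}$ is the identity. So \eqref{eq:run} gives
\begin{equation}\label{eq:big}
W_{n,0}\cdots W_{n,\Delta_{n+1}-1}=\prod_{k:\ h_{n+1,k}\ \text{large}}h_{n+1,k}^{B_{n,k}^\circ}.
\end{equation}

\subsubsection*{Part 3: The corrections and kicks are small}
We claim that for each $r\geq1$,
\begin{equation}\label{eq:small}
\sigma^{-rA_n}\max\big\{\|h\|_r:\ h\text{ a correction or kick in the $n$th word}\big\}\longrightarrow0 .
\end{equation}
Take $n$ so large that $k_n>r$. For a correction, \eqref{eq:copy} gives
\[
\sigma^{-rA_n}\|h\|_r\le\sigma^{-r(A_n+\Delta_n)}\varepsilon_n=\sigma^{(k_n-r)A_{n+1}},
\]
which tends to $0$. For a kick, use \eqref{eq:kick}, then \eqref{eq:large} for the $(n+1)$st word, then \eqref{eq:copy}. They give
\[
\sigma^{-rA_n}\|h\|_r\le C_r(7A_{n+2})^{2r+2}\,\sigma^{\,2(\Delta_n-e_n)-r(A_n+e_n+e_{n+1})}.
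\]
By \eqref{eq:scales}, the right side is $\sigma^{(2-o(1))A_{n+1}}$. In particular the proviso in \eqref{eq:kick} holds for large $n$, and \eqref{eq:small} follows.

\subsubsection*{Part 4: The maps $Y_n$}
Let $Y_n'$ be the product of the maps $h_{n+1,k}^{B_{n,k}^\circ}$ over all corrections and kicks $h_{n+1,k}$. It is the identity on $B_{n,1}^\circ$. We want
\begin{equation}\label{eq:Y}
Y_n=Y_n'\;Y_{n+1}^{B_{n,1}^\circ}\qquad\text{for all }n\geq n_0 .
\end{equation}
Iterating this formula defines $Y_n$ as an infinite product. Its factors are copies of the corrections and kicks of the $n'$th words, for all $n'>n$. A factor from the $n'$th word is a copy in a disc of radius $\sigma^{A_{n'}-A_n}$. These discs are pairwise disjoint, and only finitely many belong to each $n'$.

By \eqref{eq:copy} and \eqref{eq:small}, the $C^r$ distance of the factors from the identity tends to $0$ as $n'\to\infty$, for every $r$. Because the supports are disjoint, the product converges in every $C^r$. The limit is a smooth area-preserving bijection supported in the level $\Delta_n$ discs. Hence $Y_n\in\G$, and \eqref{eq:Y} holds.

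\subsection{Proof of Theorem \ref{thm:smooth}}

Define
\[
R_n=F_{\Delta_n}\prod_kh_{n+1,k}^{B_{n,k}^\circ}.
\]
This is a smooth area-preserving diffeomorphism of $D$, equal to $\Lambda$ near $\partial D$. By \eqref{eq:big} and \eqref{eq:Y}, the product over $k$ equals $W_{n,0}\cdots W_{n,\Delta_{n+1}-1}Y_n$. Comparing with \eqref{eq:word}, we find
\[
R_n=\Lambda\,h_{n,m}\cdots h_{n,1}.
\]
Apply this identity with $n+1$ in place of $n$. Lemma \ref{lem:spread} then says that the first return map of $R_n$ to $B_{n,1}^\circ$ is the copy of $R_{n+1}$.

Let $f=R_{n_0}$, and consider a periodic orbit of some $R_n$. If it avoids the open level $\Delta_n$ discs, then $R_n=F_{\Delta_n}$ near it, and Lemma \ref{lem:Fj} describes its return map. Otherwise it passes through $B_{n,1}^\circ$. It then corresponds to a periodic orbit of $R_{n+1}$, with conjugate linearized return map and with period smaller by the factor $3^{\Delta_n}$. Starting from an orbit of $f$, the second alternative can occur only finitely many times. This proves the theorem. \qed

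\section{The Reeb flow on $S^3$}\label{sec:reeb}

This section proves Theorem \ref{thm:B}. We suspend a map with only hyperbolic periodic points along the Hopf fibers. Parts 1 and 2 build the map from an annulus and two small discs. Parts 3 and 4 define the 1-form and check the contact condition.

\subsubsection*{Part 1: The annulus}
Blow up the four cone points of $(P,A^3)$, and fill two of the boundary circles with the map of Corollary \ref{cor:disc}. This gives a map of an annulus, of type $u_1$ along both boundary circles, with only hyperbolic periodic points. Identify the annulus with $[0,\frac12]\times\R/\Z$, with area form $dz\wedge d\varphi$. Do so in such a way that near $z_0=0$ and $z_0=\frac12$ the map is generated by $(z-z_0)u_1(\varphi)$.

Extend the map to $[0,1]\times\R/\Z$ so that it commutes with $z\mapsto1-z$. The extension is smooth. Relative to the collar flows, the mapping classes of the two halves are opposite powers of the Dehn twist. So the extension is isotopic to the identity relative to the collar flows at $z=0$ and $z=1$. By Moser's argument, it is the time-one map of a Hamiltonian $H(t,z,\varphi)$, 1-periodic in $t$, with
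\[
H=(z-1)u_1(\varphi)\ \text{ near }z=1,\qquad H=z\,u_1(\varphi)+c(t)\ \text{ near }z=0 .
\]

\subsubsection*{Part 2: The discs}
Let $N$ be a large integer, and let $u$ be either $u_N$ or
\[
u_+=u_N/(1+u_N).
\]
We claim that some disc map of type $u$ has only hyperbolic periodic points.

Identify $P$ with the Riemann sphere so that $\infty,1,-1$ are three of its cone points. Let $\Sigma\to P$ be the branched cover given by the Chebyshev polynomial of degree $N$. The sphere $\Sigma$ has one point of angle $N\pi$, and its other cone points have angle $\pi$. The complement of the cone points in $P$ has only finitely many covers of degree $N$, so some power of $A$ lifts to $\Sigma$. After passing to a further power, all cone points are fixed and unrotated.

Apply Lemma \ref{lem:germ}, with $u$ at the point of angle $N\pi$ and with $u_1$ at the others. Its hypothesis holds for $u_+$ when $N$ is large, since
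\[
2\pi N\,u_+\!\Big(\frac{s}{2\pi N}\Big)=\frac{\kappa\sin s}{1+\kappa\sin s/(2\pi N)} .
\]
Blow up the cone points, and fill those of angle $\pi$ using Corollary \ref{cor:disc}. This proves the claim. The resulting map is generated by a 1-periodic Hamiltonian that equals $Ju(\varphi)$ near the boundary.

\subsubsection*{Part 3: The 1-form}
Use coordinates $z\in[0,1]$ and $t_-,t_+\in\R/\Z$ on $S^3$ in which the standard contact form is
\[
\theta=(1-z)\,dt_-+z\,dt_+ .
\]
Put $\varphi=t_+-t_-$. Then $\theta=dt_-+z\,d\varphi=dt_++(z-1)\,d\varphi$. The set $\{z<1\}$ is the product of the $t_-$ circle with a disc, on which $(z,\varphi)$ are symplectic polar coordinates. Likewise $\{z>0\}$ is the product of the $t_+$ circle with a disc. Fix a small $\delta>0$.

On $\{\delta\le z\le1-\delta\}$ define
\[
H_-=\frac{1-2\delta}{N}\,H\Big(t_-,\ \frac{z-\delta}{1-2\delta},\ N\varphi\Big).
\]
It generates an $N$-fold cover of the map from Part 1. Near $z=\delta$ it equals $(z-\delta)u_N(\varphi)$ plus a function of $t_-$. Extend it over $\{z\le\delta\}$ by that function plus the Hamiltonian of Part 2 for $u_N$, rescaled to a disc of area $\delta$. On $\{z\le1-\delta\}$ set
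\[
\lambda=(1-H_-)\,dt_-+z\,d\varphi .
\]

On the remaining disc we use a different radial coordinate $z'\in[1-\delta,1]$. Put $J'=z'-1+\delta$. Let $H_+(t_+,z',\varphi)$ be the Hamiltonian of Part 2 for $u_+$, rescaled to area $\delta$. It equals $J'u_+(\varphi)$ on a collar. Choose a cutoff $\chi(J')$ that is supported in this collar, equals $1$ near $J'=0$, and satisfies $|J'\chi'|\le C$ with $C$ universal. Put $G=\chi H_+$, and relate the two coordinates by
\[
z=z'-G .
\]
Since $|\partial_{z'}G|\le C/N$, this is a change of coordinates for large $N$. On $\{z\geq1-\delta\}$ set
\[
\lambda=(1-H_+)\,dt_++(z'-1)\,d\varphi .
\]

The two formulas fit together smoothly. Near $z=1-\delta$ we have $z-1+\delta=J'(1-u_+)$, so
\[
H_-=J'(1-u_+)u_N=J'u_+=H_+ .
\]
Substituting $t_+=t_-+\varphi$ and $z'=z+H_+$ then turns the second formula for $\lambda$ into the first.

On each of the two solid tori, the kernel of $d\lambda$ is spanned by $\partial_{t_\pm}+X_{H_\pm}$. Its closed integral curves correspond to the periodic orbits of the time-one maps of $H_\pm$, with the same linearized return maps. By Parts 1 and 2 they are all hyperbolic.

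\subsubsection*{Part 4: The contact condition}
For $s\in[0,1]$ let $\lambda_s=(1-s)\theta+s\lambda$. A form $\alpha\,dt+\beta\,d\varphi$ with $\partial_t\beta=0$ has contact volume $(\alpha\,\partial_z\beta-\beta\,\partial_z\alpha)\,dt\wedge dz\wedge d\varphi$. For $\lambda_s$ on $\{z\le1-\delta\}$, the coefficient is
\[
1-sH_-+s\,z\,\partial_zH_- .
\]
On $\{z\geq1-\delta\}$, in the coordinate $z'$, it is
\[
(1-sH_+)\big(1-(1-s)\partial_{z'}G\big)+s\big(z'-1-(1-s)G\big)\partial_{z'}H_+ .
\]

On the annulus, $H_-$ and $\partial_zH_-$ are $O(1/N)$, uniformly in $\delta$. On the lower disc, the added function of $t_-$ is $O(1/N)$ as well. The rescaled Hamiltonians on the two discs, their radial derivatives $z\,\partial_zH_-$ and $(z'-1)\partial_{z'}H_+$, and the term $G\,\partial_{z'}H_+$ are all $O(\delta)$, with constants that depend on $N$.

Choose $N$ large and then $\delta$ small. Both coefficients are then at least $\frac12$, so every $\lambda_s$ is a contact form. By Gray's theorem, $\lambda$ pulls back under a diffeomorphism of $S^3$ to a positive function times $\theta$. Such a form is the restriction of the Liouville form of $\R^4$ to a smooth star-shaped hypersurface. Its closed Reeb orbits are all hyperbolic by Part 3. This proves Theorem \ref{thm:B}. \qed

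\end{document}
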